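\documentclass[10pt, a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{times}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ahat}{\hat{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Bord}{\Omega^{\Spin}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\grad}{grad}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title{Lattice Actions and the $\Ahat$-Genus}
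\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the $\Ahat$-conjecture of Farb and Shalen in every dimension $4k\ge8$. In particular, $\SL_4(\Z)$ acts real-analytically and ergodically, preserving a volume form, on a closed simply connected spin $8$-manifold whose Dirac operator has non-zero index. We show further that no Pontryagin number obstructs volume preserving actions of $\SL_3(\Z)$ on spin manifolds in these dimensions, prove the same for every higher rank lattice in large dimensions, and realise all values of the $\alpha$-invariant in dimensions at least eight.
\end{abstract}

\maketitle

\section{Introduction}
This paper asks whether the index of the Dirac operator restricts the actions of higher rank lattices in the way that it restricts the actions of compact Lie groups. From dimension eight onwards, we find that it does not.

We recall the vanishing theorem of Atiyah and Hirzebruch \cite{AH}: if a compact connected Lie group acts smoothly and non-trivially on a closed connected spin manifold $M$, then $\Ahat(M)=0$. A manifold with $\Ahat(M)\neq0$ therefore carries no non-trivial action of a connected semisimple Lie group with finite centre. The guiding idea of the Zimmer programme (surveyed in \cite{Fi}) is that a higher rank lattice\footnote{By this we mean an irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors, and real rank at least two. By the arithmeticity theorem of Margulis \cite{Ma}, such a group has a homomorphism with finite kernel to some $\SL_d(\Z)$. The groups $\SL_d(\Z)$, $d\ge3$, and their subgroups of finite index are examples.} should be almost as constrained as the Lie group containing it. In this spirit, the $\Ahat$-conjecture of Farb and Shalen \cite{FS} predicts that \emph{a smooth volume preserving action of a higher rank lattice on a closed connected spin manifold with non-zero $\Ahat$-genus factors through a finite group.}\footnote{We paraphrase the conjecture from memory rather than quote it. The counterexamples are real-analytic, volume preserving, ergodic and simply connected, so they apply whichever of these hypotheses one includes.}

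Our first theorem is the following.
\begin{theorem}\label{th:kummer}
For every even $m\ge4$ there is a closed, simply connected, spin manifold $X_m$ of dimension $2m$ with
\[
\Ahat(X_m)=(-1)^{m/2+1}\,2^{m-1},
\]
on which $\SL_m(\Z)$ acts real-analytically, with kernel $\{\pm1\}$, preserving a nowhere vanishing real-analytic volume form. The action is ergodic.
\end{theorem}

Section \ref{sec:prelim} fixes notation, and Th.~\ref{th:kummer} is proved in Sec.~\ref{sec:blowup}. The smooth manifold $X_m$ is the classical Kummer manifold \cite{Sp}, the blow-up of a complex torus modulo $\pm1$. Lattices are well known to act holomorphically on such manifolds; see Cantat and Zeghib \cite{CZ}. The invariant density of the holomorphic action, however, vanishes along the exceptional divisors. We remove these zeros by rescaling the radial coordinate, which changes the action near the divisors. For real blow-ups of tori this device is due to Katok and Lewis \cite{KL} (see also \cite{BF}), whose examples are the closest earlier ones to ours. A real blow-up contributes nothing to the Pontryagin numbers. The point here is that the device survives when the circle direction is collapsed as well, and that each singular point then contributes a definite amount to the index.

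Section \ref{sec:eight} examines dimension eight more closely. The $\Ahat$-genus has a refinement $\alpha:\Bord_n\to KO^{-n}(\mathrm{pt})$, and to reach its torsion values we need an example whose $\Ahat$-genus is odd. We construct one with $\Ahat=1$. Let $\Gamma_0\subset\SL_3(\Z)$ be the stabiliser of the first basis vector modulo two, a subgroup of index seven.
\begin{theorem}\label{th:alpha}
Let $n\ge8$. Every element of $KO^{-n}(\mathrm{pt})$ is the $\alpha$-invariant of a closed connected spin $n$-manifold with a faithful, real-analytic, volume preserving action of $\Gamma_0$.
\end{theorem}

Section \ref{sec:bordism} shows that the conjecture cannot be repaired by choosing a different characteristic number.
\begin{theorem}\label{th:bordism}
For each $d\ge3$ there is an integer $n_d$ with the following property. If $N$ is a closed spin manifold of dimension $4k\ge n_d$, then a positive multiple of $N$ is spin bordant to a closed, connected, simply connected manifold with a faithful, real-analytic, volume preserving action of $\SL_d(\Z)$. One may take $n_3=8$.
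\end{theorem}
By restriction, every higher rank lattice, cocompact or not, acts with finite kernel on a representative of a multiple of every spin bordism class of large dimension $4k$. This should be compared with circle actions, for which Atiyah and Hirzebruch show that the classes with a multiple so represented are exactly those with $\Ahat=0$. The proof uses local models induced from flows. This way of producing actions of semisimple groups goes back to Stuck \cite{St}, and Fisher and Melnick \cite{FM} glue such models into tori. We use flows of constant divergence on manifolds of essentially arbitrary topology, so that the induced actions preserve a volume.

The actions in Th.~\ref{th:kummer} are affine on an open set of full measure, in keeping with the classification on such sets of ergodic real-analytic actions by Rodriguez Hertz and Wang \cite{RW}. The index comes entirely from the way the remaining null set is attached. We do not settle the conjecture in dimension four, and the actions in Th.~\ref{th:alpha} and Th.~\ref{th:bordism} are in general not ergodic.

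\section{Preliminaries}\label{sec:prelim}
Throughout, ``analytic'' means real-analytic, and a \emph{volume} is an everywhere positive analytic density. A \emph{$\Gamma$-manifold} is an analytic manifold with a volume and an action of $\Gamma$ by analytic diffeomorphisms preserving it. All our closed examples are connected and oriented, and the group preserves the orientation, as one sees on the open set where the action is affine. The volume is then the same thing as an invariant volume form. We write $\vol$ for Lebesgue measure, $\mu_k$ for the group of $k$th roots of unity, and $E=\C/\Z[i]$.

\subsection{Genera and spin bordism}\label{ssec:genera}
The facts in this subsection may be found in \cite{HBJ,LM,Sto}. The ring $\Bord_*\otimes\Q\cong\Omega^{SO}_*\otimes\Q$ is polynomial, with one generator in each dimension $4k$. For that generator one may take any manifold whose number $s_{2k}=\int\sum x_i^{2k}$ is non-zero, the total Pontryagin class being written $\prod(1+x_i^2)$. The K3 surface and the spaces $\mathbb{HP}^k$, $k\ge2$, are one choice of generators.

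A \emph{genus} is a unital ring homomorphism $\varphi:\Bord_*\otimes\Q\to\C$. Genera correspond bijectively to odd formal power series $f(x)=x+\cdots$ by the rule
\[
\varphi(M)=\int_M\prod_i\frac{x_i}{f(x_i)}.
\]
The $\Ahat$-genus has $f(x)=2\sinh(x/2)$, and the signature has $f(x)=\tanh x$. The series $f(x)=x$ gives the \emph{trivial} genus, which vanishes in positive dimensions.

The map $\alpha:\Bord_*\to\bigoplus_{n\ge0}KO^{-n}(\mathrm{pt})$ is a surjective ring homomorphism. In dimension eight it is $\Ahat:\Bord_8\to\Z$, and multiplication by a generator of $KO^{-8}(\mathrm{pt})$ is the periodicity isomorphism.

\subsection{Resolutions}
Our groups have no small invariant neighbourhoods of their fixed points, so equivariant cutting and pasting must be done with germs.
\begin{definition}
A \emph{singular $\Gamma$-manifold} $(A,C)$ is a locally compact Hausdorff $\Gamma$-space $A$ with a finite invariant subset $C$, together with the structure of a $\Gamma$-manifold on $A\setminus C$. A \emph{resolution} is a $\Gamma$-manifold $R$ with a continuous, proper, equivariant map $\pi:R\to A$ that is an isomorphism of $\Gamma$-manifolds over $A\setminus C$.

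An \emph{isomorphism of germs} from $(A,C)$ to $(A',C')$ is a homeomorphism $h:U\to U'$ between open neighbourhoods of $C$ and $C'$, with $h(C)=C'$, which is a volume preserving analytic diffeomorphism off $C$, and such that each $\gamma\in\Gamma$ satisfies $h\gamma=\gamma h$ on some neighbourhood $U_\gamma$ of $C$.
\end{definition}
\begin{lemma}\label{lem:transplant}
Given such an $h$ and a resolution $\pi:R\to A$, the space
\[
R'=(A'\setminus C')\cup_{h\pi}\pi^{-1}(U)
\]
is a resolution of $(A',C')$.
\end{lemma}
\begin{proof}
The two open pieces are glued by a volume preserving analytic diffeomorphism. They are the full preimages of $A'\setminus C'$ and $U'$ under the evident continuous map $R'\to A'$. It follows that $R'$ is Hausdorff and that this map is proper. Let $\Gamma$ act on $A'\setminus C'$ as given, and on $\pi^{-1}(C)$ as it does in $R$. On $\pi^{-1}(U_\gamma)$ the element $\gamma$ then acts exactly as it does in $R$. It is thus analytic and volume preserving everywhere.
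\end{proof}

\section{A volume preserving blow-up}\label{sec:blowup}
We first build the local model, then compute what it contributes to a genus, and finally insert it into the Kummer orbifold.

\subsection{A rescaled local model}
Fix $m\ge2$.
\begin{definition}
A \emph{dilation manifold} is an analytic manifold $Z$ with a volume $\nu$ and an analytic action $\delta$ of $\C^\times$ such that $\delta_\lambda^*\nu=|\lambda|^{2m}\nu$. We associate to it the manifold
\[
R(Z)=\big((\C^m\setminus0)\times Z\big)/\C^\times\cong S^{2m-1}\times_{S^1}Z,\qquad[\lambda v,z]=[v,\delta_\lambda z].
\]
\end{definition}
\begin{lemma}\label{lem:induce}
The manifold $R(Z)$ has a natural volume. It is preserved by $[v,z]\mapsto[gv,z]$ for every $g\in\mathrm{GL}_m(\C)$ with $|\det g|=1$.
\end{lemma}
\begin{proof}
The action $(v,z)\mapsto(\lambda v,\delta_\lambda^{-1}z)$ is free and proper, and preserves $\vol\times\nu$. Let $\xi_1$, $\xi_2$ be the vector fields generating the subgroups $e^t$ and $e^{i\theta}$. They are $\C^\times$-invariant and span the tangent spaces of the orbits. Hence $(\vol\times\nu)(\xi_1,\xi_2,\,\cdot\,)$ descends to a volume on the quotient. The map $g$ preserves $\vol\times\nu$, $\xi_1$ and $\xi_2$.
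\end{proof}
The basic example is $Z=\C^\times\times F$ with $\nu=|\lambda|^{2m-2}\vol\times\nu_F$, where $\C^\times$ acts on the first factor. Evaluating on the slice $\lambda=1$, we see that $[v,(\lambda,y)]\mapsto(\lambda v,y)$ is a volume preserving identification
\begin{equation}\label{eq:basic}
R(\C^\times\times F)=\big((\C^m\setminus0)\times F,\ \vol\times\nu_F\big).
\end{equation}

Let $G_m$ denote the group of all linear or conjugate-linear automorphisms of $\C^m$ that preserve $\vol$. The scalars $\mu_k$ form a normal subgroup.
\begin{proposition}\label{prop:model}
The cone $\C^m/\mu_k$, with its action of $G_m/\mu_k$, has a resolution $\pi:R_k\to\C^m/\mu_k$. As a manifold $R_k$ is the total space of $\Oo(-k)\to\CP^{m-1}$, and $\pi$ differs from the holomorphic blow-down by a radial reparametrisation of the fibres.
\end{proposition}
\begin{proof}
Take $Z=\C$ with
\begin{equation}\label{eq:rescale}
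\delta_\lambda w=|\lambda|^m\left(\frac{\lambda}{|\lambda|}\right)^kw,\qquad\nu=\frac{\vol}{mk}.
\end{equation}
This is a dilation manifold, and we set $R_k=R(Z)$. The map $\lambda\mapsto\delta_\lambda1$ identifies $\C^\times/\mu_k$ with $Z\setminus0$, and pulls $\nu$ back to $|\lambda|^{2m-2}\vol$. By Eq.~\ref{eq:basic}, the formula $\pi[v,\delta_\lambda1]=\lambda v$ defines a volume preserving analytic diffeomorphism $R(Z\setminus0)\to(\C^m\setminus0)/\mu_k$. Put $\pi[v,0]=0$. Since $|\pi[v,w]|=|v||w|^{1/m}$, the map $\pi$ is continuous and proper.

Linear elements of $G_m$ act as in Lemma \ref{lem:induce}. A conjugate-linear $g$ acts by $[v,w]\mapsto[gv,\bar w]$. This fixes $\xi_1$ and reverses $\xi_2$, so it also preserves the volume. The subgroup $\mu_k$ acts trivially, and $\pi$ is equivariant.

Finally, for $|v|=1$ the map $[v,w]\mapsto w\,v^{\otimes k}$ identifies $R_k$ with $\Oo(-k)$, and $\pi$ becomes $w\mapsto w|w|^{k/m-1}$ followed by the blow-down.
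\end{proof}
The holomorphic action is the one obtained with $|\lambda|^k$ in place of $|\lambda|^m$ in Eq.~\ref{eq:rescale}. The angular weight $k$ determines the topology, and the radial weight $m$ is chosen independently to secure the volume.

\subsection{The genus of a resolved orbifold}
Let $\Delta$ be a finite group of orientation preserving isometries of $E^m$, acting freely outside a finite set, and let $Q=E^m/\Delta$, with singular set $C$. Let $\Gamma\subset\SL_m(\Z)$ commute with $\Delta$. Suppose that each $c\in C$ is given a chart $v\mapsto\tilde c+\iota_cv$, where $\tilde c\in E^m$ lifts $c$, and $\iota_c$ is a real-linear isometry of $\C^m$ identifying $\mu_{k(c)}$ with the stabiliser of $\tilde c$. Put $\eps(c)=\det_\R\iota_c=\pm1$. We call the charts \emph{compatible} if every $\gamma\in\Gamma$, read in the charts at $c$ and $\gamma c$, is given by an element $g(\gamma,c)$ of $G_m/\mu_{k(c)}$.

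\begin{proposition}\label{prop:orbifold}
Compatible charts determine a resolution $M\to Q$, in which a neighbourhood of each $c$ is replaced by a disc bundle in $\Oo(-k(c))$. For every genus,
\begin{equation}\label{eq:genus}
\varphi(M)=-\sum_{c\in C}\eps(c)\,\Res_{x=0}\frac{\ud x}{f(x)^m\,f(k(c)x)}.
\end{equation}
If $\Delta$ is $\mu_2$ or $\mu_4$, acting by scalars, then $M$ is simply connected.
\end{proposition}
\begin{proof}
The group $\Gamma$ acts on $\coprod_c\C^m/\mu_{k(c)}$ by $\gamma(c,v)=(\gamma c,g(\gamma,c)v)$, and the charts are an isomorphism of germs from this space to $(Q,C)$. Prop.~\ref{prop:model} and Lemma \ref{lem:transplant} give $M$. The radial reparametrisation may be altered near the zero section so as to become a diffeomorphism. Thus $M$ is diffeomorphic to the manifold obtained by the ordinary blow-up in each chart, and we compute with the latter.

Write the total space of $\Oo(-k)$ as $N=((\C^m\setminus0)\times\C)/\C^\times$, where $\lambda\cdot(v,w)=(\lambda v,\lambda^{-k}w)$. Let $H\to N$ be the pull-back of $\Oo(1)$. The $v_j$ are sections of $H$, and $w$ is a section of $H^{-k}$ vanishing transversely on $\CP^{m-1}$. The differential of the quotient map is a surjection
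\[
q:H^{\oplus m}\oplus H^{-k}\to TN
\]
with kernel spanned by $(v,-kw)$. Let $K$ be a small compact neighbourhood of $\CP^{m-1}$. Give $H$ a hermitian metric and a unitary connection such that $w$ is parallel outside $K$. By a partition of unity, choose a linear form $\ell$ on $H^{\oplus m}\oplus H^{-k}$ with $\ell(v,-kw)=1$ everywhere and $\ell(a,b)=-b/(kw)$ outside $K$. Then $(q,\ell)$ is an isomorphism onto $TN\oplus\C$. Outside $K$ it takes our connection to the flat one, because the flat coordinates there are $w^{1/k}v_j$, with coordinate fields $w^{-1/k}\partial/\partial v_j$.

We have so produced a connection on $TM\oplus\R^2$ which is flat away from the sets $K$. Near each of them its Chern roots are $\eta,\dots,\eta,-k\eta$, where $\eta$ is the first Chern form of $H$. The compactly supported form $-k\eta$ is Poincar\'e dual to $\CP^{m-1}$, so $\int_N\eta^m=-1/k$ in the complex orientation. The contribution of $c$ to $\varphi(M)$ is therefore $-\eps(c)/k$ times the coefficient of $x^m$ in $(x/f(x))^m\cdot kx/f(kx)$. This is Eq.~\ref{eq:genus}.

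Now let $\Delta$ be $\mu_2$ or $\mu_4$. The group $\pi_1(Q\setminus C)=\Z[i]^m\rtimes\Delta$ is generated by its elements with non-trivial linear part. Each of these fixes a point of $\C^m$, and so is conjugate to a loop in the link of a singular point. The disc bundles are simply connected, and van Kampen's theorem gives $\pi_1(M)=1$.
\end{proof}

We record the residues that we need. For the $\Ahat$-genus put $y=2\sinh(x/2)$. Then $\ud y=\cosh(x/2)\,\ud x$ and $\cosh^2(x/2)=1+y^2/4$, so that
\begin{equation}\label{eq:resA}
\begin{aligned}
\Res\frac{\ud x}{f(x)^mf(2x)}&=\Res\frac{\ud y}{2y^{m+1}(1+y^2/4)}=\frac12\left(-\frac14\right)^{m/2}\quad(m\text{ even}),\\
\Res\frac{\ud x}{f(x)^4f(4x)}&=\Res\frac{\ud y}{4y^5(1+y^2/4)(1+y^2/2)}=\frac7{64}.
\end{aligned}
\end{equation}
For the signature, $y=\tanh x$ gives
\begin{equation}\label{eq:resL}
\begin{aligned}
\Res\frac{\ud x}{f(x)^4f(2x)}&=\Res\frac{(1+y^2)\,\ud y}{2y^5(1-y^2)}=1,\\
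\Res\frac{\ud x}{f(x)^4f(4x)}&=\Res\frac{(1+6y^2+y^4)\,\ud y}{4y^5(1-y^4)}=\frac12.
\end{aligned}
\end{equation}

\subsection{Proving the first theorem}\label{ssec:kummer}
Let $m\ge4$ be even. Take $\Delta=\mu_2$, $\Gamma=\SL_m(\Z)$, and $\iota_c=\mathrm{id}$ at each of the $4^m$ singular points. These charts are compatible, with $g(\gamma,c)=\gamma$. Let $X_m$ be the resolution given by Prop.~\ref{prop:orbifold}. It is simply connected, and
\begin{equation}\label{eq:kummergenus}
\varphi(X_m)=-4^m\Res\frac{\ud x}{f(x)^mf(2x)}.
\end{equation}
By Eq.~\ref{eq:resA}, $\Ahat(X_m)=(-1)^{m/2+1}2^{m-1}$.

We next find a spin structure. The two elements of $\Spin(2m)$ over $-1$ are $\pm\omega$, where $\omega=e_1\cdots e_{2m}$. Both are involutions, since $4$ divides $2m$, and they give the two spin structures on $(\C^m\setminus0)/\mu_2$. The total space of $\Oo(-2)$ has first Chern class $(m-2)c_1(H)$, so it is spin, and its spin structure restricts to one of these two. Let $-1$ act on the trivial bundle $E^m\times\Spin(2m)$ through the corresponding lift. We obtain a spin structure on $Q\setminus C$. As the charts are translates of one another, it extends over every disc bundle.

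An element of $\SL_m(\Z)$ acts trivially on $Q$ only if it is $\pm1$. The action on $E^m$ is ergodic, because every non-trivial character has an infinite orbit. The exceptional sets have measure zero, so the action on $X_m$ is ergodic too. This proves Th.~\ref{th:kummer}.

\section{$\alpha$-invariants and manifolds of dimension eight}\label{sec:eight}
\subsection{Connected sums}
Let $\Gamma\subset\SL_d(\Z)$ and $n>2d$. We let $\Gamma$ act on $V=\C^d\oplus\R^{n-2d}$ through the first summand.
\begin{definition}
A point $p$ of an $n$-dimensional $\Gamma$-manifold $M$ is \emph{standard} if there is a volume preserving analytic chart $h:D\to M$, defined on an open ball $D\subset V$ about the origin, with $h(0)=p$ and $h\gamma=\gamma h$ on $D\cap\gamma^{-1}D$ for all $\gamma$.
\end{definition}
An action with a standard point is faithful. It has infinitely many standard points, since all points of $h(D\cap\R^{n-2d})$ are standard. For example, let $m>d$ be even, and embed $\SL_d(\Z)$ in $\SL_m(\Z)$ as the upper left block. If $z\in E^{m-d}$ and $2z\ne0$, the image of $(0,z)$ is a standard point of $X_m$.

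The following is the gluing of Katok and Lewis \cite{KL}.
\begin{lemma}\label{lem:sum}
If $M_1$, $M_2$ are connected, oriented, $n$-dimensional $\Gamma$-manifolds with standard points, then so is $M_1\#M_2$.
\end{lemma}
\begin{proof}
Let $R=((V\setminus0)\times\R)/\R^{>0}\cong S^{n-1}\times\R$, where $[tv,s]=[v,t^ns]$. As in Lemma \ref{lem:induce}, contracting $\vol\times|\ud s|/n$ with the generator of the action gives an invariant volume on $R$. The map $[v,s]\mapsto|s|^{1/n}v$ identifies each of $\{s>0\}$ and $\{s<0\}$ with $(V\setminus0,\vol)$. Thus $R$ resolves the one-point union $V\vee V$, and Lemma \ref{lem:transplant} gives a resolution of $M_1\vee M_2$. After composing one chart with a reflection of $\R^{n-2d}$ if necessary, this resolution is the oriented connected sum. The other standard points remain standard.
\end{proof}

\subsection{Two eight-manifolds}
We now let $\SL_3(\Z)$ act on the first three coordinates of $E^4$. The spare coordinate allows us to reverse the orientation of a chart without losing compatibility. Dividing by a conjugate-linear involution to reach a $\Spin(7)$-structure, and using translations to remove fixed points, are devices borrowed from Joyce \cite{Jo}.
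\begin{proposition}\label{prop:eight}
There are closed connected spin $8$-manifolds $W$ and $B$ such that
\begin{enumerate}
\item $W$ is a simply connected $\SL_3(\Z)$-manifold with a standard point, $\Ahat(W)=2$ and $\sign(W)=112$;
\item $B$ is a $\Gamma_0$-manifold with a standard point, and $\Ahat(B)=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $b=(1+i)/2\in E$, so that $2b=0$ and $ib=b$. The scalar $-1$ fixes $256$ points of $E^4$, and $i$ fixes the $16$ points of $\{0,b\}^4$. Thus $E^4/\mu_4$ has $16$ singular points with $k=4$, and $120$ with $k=2$.

Define
\[
\sigma(z)=(\bar z_1+b,\ \bar z_2,\ \bar z_3,\ i\bar z_4+b).
\]
This isometry preserves the orientation, and satisfies $\sigma^2=1$ and $\sigma(iz)=-i\sigma(z)$. Together with $\mu_4$ it generates a group $\Delta'$ of order eight. The equation $\sigma(z)=\pm z$ implies $\pm z_1-\bar z_1\equiv b$ modulo $\Z[i]$, and $\sigma(z)=\pm iz$ implies $i(\pm z_4-\bar z_4)\equiv b$. In each case the left side is real or purely imaginary, and no representative of $b$ is either. So the elements of $\Delta'\setminus\mu_4$ have no fixed points, and $E^4/\Delta'$ has $8$ singular points with $k=4$, and $60$ with $k=2$. The group $\Gamma_0$ consists of real matrices and fixes $(b,0,0,b)$, so it commutes with $\Delta'$.

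We treat the pairs $(\Delta,\Gamma)=(\mu_4,\SL_3(\Z))$ and $(\Delta',\Gamma_0)$ together. At the points with $k=4$ take $\iota_c=\mathrm{id}$. At the points with $k=2$ we make one and the same choice, either $\iota_c=\mathrm{id}$ or
\[
\iota_c(z)=(z_1,z_2,z_3,\bar z_4),
\]
and write $\eps=1$ or $\eps=-1$ accordingly. In either system of coordinates the elements of $\Gamma$ and the scalar $i$ are complex linear, and the linear part of $\sigma$ is conjugate-linear. So the charts are compatible for either choice.

We choose $\eps$ to make the resolution spin. Let $\kappa$ be the K\"ahler form of $\C^4$ and $\Theta=\ud z_1\wedge\dots\wedge\ud z_4$. We have $\sigma^*\kappa=-\kappa$ and $\sigma^*\Theta=i\bar\Theta$, so the linear parts of the elements of $\Delta'$ preserve the Cayley form
\[
\tfrac12\kappa^2+\mathrm{Re}\big(e^{-i\pi/4}\Theta\big).
\]
Its stabiliser is a copy of $\Spin(7)$ containing $\mathrm{SU}(4)$ \cite{Jo}. Being simply connected, this group lifts to $\Spin(8)$, and the lift gives $Q\setminus C$ a spin structure. Near a point with $k=4$ this is the spin structure determined by the trivialisation $\Theta$ of the canonical bundle. The form $\Theta$ extends without zeros to the total space of $\Oo(-4)\to\CP^3$, so the spin structure extends too. Near the points with $k=2$ the spin structure is given by one lift $\pm\omega$ of $-1$, the same at each point. As in Sec.~\ref{ssec:kummer}, one of the two lifts extends over $\Oo(-2)$. Conjugation of the last coordinate is a reflection, and so interchanges $\omega$ and $-\omega$. The spin structure therefore extends for one of our two choices. We make that choice, and call the resolutions $W$ and $B$.

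By Eq.~\ref{eq:genus} and Eq.~\ref{eq:resA},
\[
\Ahat(W)=-16\cdot\frac7{64}-120\cdot\frac{\eps}{32}=-\frac{7+15\eps}{4}.
\]
This is an integer, since $W$ is spin. Hence $\eps=-1$ and $\Ahat(W)=2$. Eq.~\ref{eq:resL} then gives $\sign(W)=-8+120=112$. The orbifold underlying $B$ has half as many singular points of each kind, so $\Ahat(B)=1$. The manifold $W$ is simply connected by Prop.~\ref{prop:orbifold}. In both manifolds the image of $(0,0,0,z_4)$ is standard when $2z_4\ne0$.
\end{proof}

We may now prove Th.~\ref{th:alpha}. For $n=8$, Lemma \ref{lem:sum} applied to copies of $B$ and $-B$ realises every integer. For $n>8$, the class $\alpha(B)$ generates $KO^{-8}(\mathrm{pt})$, so every element of $KO^{-n}(\mathrm{pt})$ is $\alpha(B\times N)$ for some closed spin manifold $N$ of dimension $n-8$. We may take $N$ to be connected. Give it an analytic structure, a volume, and the trivial action.

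\section{A realisation theorem for bordism classes}\label{sec:bordism}
In this section $\Gamma=\SL_d(\Z)$ with $d\ge3$. We call a $\Gamma$-manifold \emph{admissible} if it is closed, connected, simply connected and spin, and has a standard point. Thus $X_m$ is admissible for every even $m>d$. Let $I\subset\Bord_*\otimes\Q$ be the span of the classes of admissible manifolds.

The product of an admissible manifold with K3 or $\mathbb{HP}^k$, carrying the trivial action, is admissible. (Any volume is locally Lebesgue measure in suitable analytic coordinates.) Hence $I$ is an ideal. By Lemma \ref{lem:sum}, any integer combination of admissible manifolds of one dimension is spin bordant to a single admissible manifold. To prove Th.~\ref{th:bordism} it is therefore enough to show that $I$ contains everything of large dimension, and everything of dimension at least eight when $d=3$.

\subsection{Bundles over projective space}
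The next proposition supplies most of $I$.
\begin{proposition}\label{prop:bundle}
Let $m>d$ be even. Let $Z_0$ be a closed, connected, simply connected, analytic Riemannian manifold of dimension at least four, with an isometric circle action that has a free orbit. If $Y=S^{2m-1}\times_{S^1}Z_0$ is spin, then it is spin bordant to an admissible manifold.
\end{proposition}
\begin{proof}
Write $\dim Z_0=j+1$ and $F=S^{j-1}$. The exponential map identifies a closed tube about the free orbit with $S^1\times D^j$, analytically and equivariantly. Let $Z_1$ be the complement of its interior, with boundary $\Sigma=S^1\times F$. As $j\ge3$, the manifold $Z_1$ is connected and simply connected.

We begin by completing $Z_1$ to a dilation manifold. Solve the Dirichlet problem
\[
\Div\grad g=2m,\qquad g|_\Sigma=0.
\]
The solution is $S^1$-invariant by uniqueness. The metric and the boundary are analytic, so $g$ is analytic up to the boundary, by Morrey and Nirenberg \cite{MN}. By the maximum principle and Hopf's lemma, $\xi=\grad g$ points strictly outwards along $\Sigma$. Its backward flow is thus defined for all time, and a backward trajectory leaving $\Sigma$ never returns to it. The flow therefore embeds $\Sigma\times(-\infty,0]$ analytically as an open subset of $Z_1$. On this subset $\xi=\partial/\partial t$, and the Riemannian volume is $e^{2mt}|\ud t\,\ud\theta|\times\nu_F$ for some volume $\nu_F$ on $F$. Set
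\[
Z=Z_1\cup(\Sigma\times\R),
\]
and extend $\xi$, the circle action and the volume by the same formulas. Now $\xi$ is complete, has divergence $2m$, and commutes with the circle action. Letting $e^{t+i\theta}$ act by the flow for time $t$ and rotation through $\theta$ makes $Z$ a dilation manifold. It contains the invariant open set $\Sigma\times\R=\C^\times\times F$, with exactly the volume appearing in Eq.~\ref{eq:basic}.

Define $\rho:Z\to[0,\infty)$ to be $|\lambda|$ on $\C^\times\times F$ and zero elsewhere. For $r>0$ the set $\{\rho>r\}$ is open, $\{\rho\ge r\}=\delta_r(\Sigma\times[0,\infty))$ is closed, and $\{\rho\le r\}=\delta_rZ_1$ is compact. So $\rho$ is continuous and proper. Let $A$ be $\C^m\times F$ with $\{0\}\times F$ collapsed to a point. Define $\pi:R(Z)\to A$ by Eq.~\ref{eq:basic} on $R(\C^\times\times F)$, sending everything else to that point. The norm of the $\C^m$-component of $\pi[v,z]$ is $|v|\rho(z)$. Hence $\pi$ is continuous and proper, and is a resolution for the action of $\Gamma\subset\SL_m(\Z)$.

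Let $p$ be a standard point of $X_m$, and let $A'$ be $X_m\times F$ with $\{p\}\times F$ collapsed. The chart at $p$ gives an isomorphism of germs from $A$ to $A'$. Lemma \ref{lem:transplant} yields a closed $\Gamma$-manifold $M$, which has standard points in $(X_m\setminus\{p\})\times F$. Let $X^\circ$ be the complement in $X_m$ of a small open ball about $p$. Then
\begin{align*}
M&\cong(X^\circ\times F)\ \cup_{S^{2m-1}\times F}\ (S^{2m-1}\times_{S^1}Z_1),\\
Y&\cong(S^{2m-1}\times D^j)\ \cup_{S^{2m-1}\times F}\ (S^{2m-1}\times_{S^1}Z_1),
\end{align*}
with the same gluing map $[v,(\zeta,y)]\mapsto(\zeta v,y)$ in both. The two pieces of $M$ are simply connected, and so is $M$. Attaching $X^\circ\times D^j$ to one end of $Y\times[0,1]$ along $S^{2m-1}\times D^j$ gives a bordism from $Y$ to $M$. Both parts are spin and the attaching region is simply connected, so the bordism is spin.
\end{proof}

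We apply this to $Z_0=\CP^{r-1}$, with the circle acting with weights $a=(a_1,\dots,a_r)$, and write $Y(a)\to\CP^{m-1}$ for the resulting projective bundle. For suitable generators $u$ and $x$, with $u$ pulled back from the base,
\[
H^*(Y(a);\Z)=\Z[u,x]\Big/\Big(u^m,\ \prod_l(x+a_lu)\Big).
\]
As a real bundle, $TY(a)$ is stably a sum of complex line bundles with first Chern classes $u$ ($m$ times) and $x+a_lu$. In particular $Y(a)$ is spin when $r$ and $\sum a_l$ are even. We orient it so that $\int u^{m-1}x^{r-1}=1$.

\begin{lemma}\label{lem:generators}
Let $m>d$ be even. Then $I$ contains a polynomial generator of $\Bord_*\otimes\Q$ in every dimension $4k\ge2m+4$.
\end{lemma}
\begin{proof}
Write $2k=m+r-2$, so that $r\ge4$ is even. As $u^{2k}=0$, we have
\[
s_{2k}(Y(a))=\int\sum_l(x+a_lu)^{2k},
\]
which is a homogeneous polynomial in $a$ of degree $m-1$. At $a=(1,0,\dots,0)$ the relation $x^r=-ux^{r-1}$ gives $\int u^lx^{2k-l}=(-1)^{m-1-l}$ for $0\le l\le m-1$. The value of the polynomial there is
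\[
\sum_{l=0}^{m-1}(-1)^{m-1-l}\binom{2k}{l}-(r-1)=\binom{2k-1}{m-1}-(r-1)\ge2k-r>0.
\]
Consequently $s_{2k}(Y(a))\ne0$ for $a=(t,1,0,\dots,0)$ with $t$ a large odd integer. For these weights $Y(a)$ is spin, and the orbit of $[0:1:1:0:\dots:0]$ is free. Prop.~\ref{prop:bundle} shows that $Y(a)$ lies in $I$.
\end{proof}

\subsection{Genera vanishing on admissible manifolds}
It remains to deal with the finitely many generators of small dimension. The first half of the next proof follows Ochanine's characterisation of elliptic genera by their vanishing on projective bundles \cite{Oc}.
\begin{lemma}\label{lem:trivial}
A genus that vanishes on $I$ is trivial.
\end{lemma}
\begin{proof}
Let $\varphi$ be such a genus, with series $f(x)=x+\beta x^3+\cdots$. Consider $\CP^3$ with weights $(1,0,0,0)$. Integrating the characteristic class of the vertical tangent bundle over the fibre gives the power series
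\[
\Phi(u)=\big(\Res_{x=0}+\Res_{x=-u}\big)\frac{\ud x}{f(x)^3f(x+u)},
\]
which is odd and independent of $m$.

Suppose that $\Phi(u)=cu^e+\cdots$ with $c\neq0$, so that $e$ is odd. Choose an odd $q\ge3$ such that the even number $m=qe+1$ exceeds $d$. Let $Z_0=(\CP^3)^q$, with weights $(2,0,0,0)$ on the first factor and $(1,0,0,0)$ on the others. There is a free orbit, and $Y=S^{2m-1}\times_{S^1}Z_0$ has $w_2(Y)=(m+q+1)u=0$. So $Y$ lies in $I$, by Prop.~\ref{prop:bundle}. But $\varphi(Y)$ is the coefficient of $u^{m-1}$ in
\[
\left(\frac{u}{f(u)}\right)^m\Phi(2u)\,\Phi(u)^{q-1},
\]
and this is $2^ec^q\neq0$. We conclude that $\Phi=0$.

Put $\psi=1/f$. The two residues are $\frac12\psi''(u)-3\beta\psi(u)$ and $-\psi(u)^3$. Thus $\psi''=2\psi^3+6\beta\psi$, which integrates to $(\psi')^2=\psi^4+6\beta\psi^2+\tau$ for some constant $\tau$. Equivalently,
\[
(f')^2=1+6\beta f^2+\tau f^4.
\]
For such a series Euler's duplication formula (see \cite{HBJ}) reads $f(2x)=2ff'/(1-\tau f^4)$. Substituting $y=f(x)$ in Eq.~\ref{eq:kummergenus}, we find
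\[
\varphi(X_m)=-\frac{4^m}{2}\,\Res\frac{P(y)\,\ud y}{y^{m+1}},\qquad P(y)=\frac{1-\tau y^4}{1+6\beta y^2+\tau y^4}.
\]
The left side vanishes for all even $m>d$, so the even series $P$ is a polynomial. If $\tau\ne0$, then $P(0)=1$ while $P(y)\to-1$ as $y\to\infty$, which is impossible. So $\tau=0$, and then $\beta=0$ as well. Hence $f(x)=x$.
\end{proof}

\subsection{Proving the realisation theorem}
By Lemma \ref{lem:generators}, the graded algebra $(\Bord_*\otimes\Q)/I$ is generated by finitely many elements of positive degree. By Lemma \ref{lem:trivial}, every homomorphism from it to $\C$ kills these elements. The Nullstellensatz shows that they are nilpotent. The algebra therefore vanishes in all large degrees, which proves the existence of $n_d$.

Now let $d=3$. The manifolds $X_4$ and $W$ are admissible. By Eq.~\ref{eq:resL}, Eq.~\ref{eq:kummergenus} and Prop.~\ref{prop:eight}, their pairs $(\Ahat,\sign)$ are $(-8,-256)$ and $(2,112)$. These are linearly independent, so $I$ contains the two-dimensional space $\Bord_8\otimes\Q$. Lemma \ref{lem:generators} with $m=4$ places a generator in $I$ in each dimension $4k\ge12$. We may thus write $\Bord_*\otimes\Q=\Q[y_1,y_2,\dots]$, with $y_k$ of dimension $4k$, in such a way that $I$ contains $y_1^2$ and every $y_k$ with $k\ge2$. Each monomial of dimension at least eight is divisible by one of these. This completes the proof of Th.~\ref{th:bordism}.

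\subsection{Summary}
We have resolved flat orbifolds without losing their invariant volume (Prop.~\ref{prop:orbifold}), and so obtained ergodic analytic actions of higher rank lattices on spin manifolds with non-zero $\Ahat$-genus in every dimension $4k\ge8$. Together with the bundles of Prop.~\ref{prop:bundle}, these examples leave no rational bordism obstruction to volume preserving actions of $\SL_3(\Z)$ in those dimensions, and none to actions of any given higher rank lattice in large dimensions. Only the four-dimensional case of the $\Ahat$-conjecture is left undecided here.

\begin{thebibliography}{99}

\bibitem{AH}
M.~F. Atiyah and F.~Hirzebruch, \emph{Spin-manifolds and group actions}, Essays on Topology and Related Topics, Springer, 1970, pp.~18--28.

\bibitem{BF}
E.~J. Benveniste and D.~Fisher, \emph{Nonexistence of invariant rigid structures and invariant almost rigid structures}, arXiv:math/0401104.

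\bibitem{CZ}
S.~Cantat and A.~Zeghib, \emph{Holomorphic actions, Kummer examples, and Zimmer program}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 447--489.

\bibitem{FS}
B.~Farb and P.~Shalen, \emph{Real-analytic actions of lattices}, Invent. Math. \textbf{135} (1999), 273--296.

\bibitem{Fi}
D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, Geometry, Rigidity, and Group Actions, University of Chicago Press, 2011; arXiv:0809.4849.

\bibitem{FM}
D.~Fisher and K.~Melnick, \emph{Smooth and analytic actions of $SL(n,\mathbf R)$ and $SL(n,\mathbf Z)$ on closed $n$-dimensional manifolds}, arXiv:2210.09516.

\bibitem{HBJ}
F.~Hirzebruch, T.~Berger and R.~Jung, \emph{Manifolds and modular forms}, Vieweg, 1992.

\bibitem{Jo}
D.~D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{KL}
A.~Katok and J.~Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. \textbf{93} (1996), 253--280.

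\bibitem{LM}
H.~B. Lawson and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem{Ma}
G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MN}
C.~B. Morrey and L.~Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{10} (1957), 271--290.

\bibitem{Oc}
S.~Ochanine, \emph{Sur les genres multiplicatifs d\'efinis par des int\'egrales elliptiques}, Topology \textbf{26} (1987), 143--151.

\bibitem{RW}
F.~Rodriguez Hertz and Z.~Wang, \emph{Real-analytic actions of higher-rank lattices preserving an ergodic volume}, arXiv:2611.27557.

\bibitem{Sp}
E.~Spanier, \emph{The homology of Kummer manifolds}, Proc. Amer. Math. Soc. \textbf{7} (1956), 155--160.

\bibitem{Sto}
R.~E. Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

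\bibitem{St}
G.~Stuck, \emph{Minimal actions of semisimple groups}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 821--831.

\end{thebibliography}
\end{document}
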